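\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\diag}{\operatorname{diag}}

\title{An improved bound for $SL_3$ Maass forms on maximal flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

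\begin{document}

\begin{abstract}
We study Hecke--Maass cusp forms attached to a cubic central simple algebra over $\Q$, with regular spectral parameter of size $t$. We show that their $L^2$ norm on a unit ball in a maximal flat is $O(t^{1/2+\epsilon})$, and that it is $O(t^{1/2-1/184+\epsilon})$ for a division algebra. The previous exponent was $3/4-1/12000+\epsilon$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a congruence quotient $X$ of $S=SL_3(\R)/SO(3)$ attached to a central simple algebra $D$ of degree three over $\Q$, as in Section \ref{notation}. Either $D$ is a division algebra and $X$ is compact, or $D=M_3(\Q)$. Throughout, $\psi$ is an $L^2$-normalised Hecke--Maass cusp form on $X$ with spectral parameter $t\lambda$, where $t>1$ and $\lambda$ lies in a fixed compact set $B^*$ of regular elements of $\ga^*$. We are interested in the size of $\psi$ on a unit ball $E$ in a maximal flat, which may vary within a compact set $\Omega\subseteq X$.

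Marshall proved the local bound $\|\psi|_E\|_2\ll t^{3/4}$ in \cite{Ma2}. In \cite{Ma3} he used Hecke operators to lower the exponent to $3/4-1/12000+\epsilon$, and we know of no later improvement. Our result is the following.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is $C=C(X,B^*,\Omega,\epsilon)$ such that
\[
\|\psi|_E\|_2\le Ct^{1/2+\epsilon}.
\]
If $D$ is a division algebra, then
\[
\|\psi|_E\|_2\le Ct^{1/2-1/184+\epsilon}.
\]
\end{theorem}

The exponent $1/2$ is a threshold for two reasons. First, the exponent $3/4$ comes from frequencies on $E$ near the Weyl orbit of $t\lambda$, while the local bound at generic frequencies is $t^{1/2}$. To pass $1/2$ one has to gain at every frequency. Secondly, Bernstein's inequality on $E$ turns a bound $t^\sigma$ into a pointwise bound $t^{1+\sigma}$. Any $\sigma<1/2$ therefore improves Sarnak's local sup norm bound $t^{3/2}$ \cite{Sa}, which is a problem with its own history (see \cite{Ma4}).

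One expects that $\|\psi|_E\|_2\ll t^\epsilon$. We do not prove this; it would give the pointwise bound $t^{1+\epsilon}$. We also do not pass $1/2$ when $D=M_3(\Q)$. For other work on flats, see the results of Michels \cite{Mi} and Harris \cite{Ha} on periods. Li and Young \cite{LY} have a sharp bound for the restriction of forms on $SL_3(\Z)$ to $GL_2\times\R^+$.

\subsection{Outline of the proof}

We write $\psi$ as an average over $k\in SO(3)$ of translates of a microlocal lift $\phi$, of the kind constructed in \cite{SV1}. The translate by $k$ oscillates along $E$ with frequency $t\mu(k)$, where $\mu(k)$ is the diagonal part of $k\lambda k^{-1}$. Those $k$ at distance $\kappa$ from the Weyl group contribute to $\|\psi|_E\|_2^2$ at most $t/\kappa$ times the mass of $\phi$ in a tube of width $\kappa$ about a flat. Here $t^{-1/2}\le\kappa\ll1$. To reach $1/2$, we must show that this mass is $\ll\kappa^{1-\epsilon}$.

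We do this by the amplification method of Iwaniec and Sarnak \cite{IS}, with the two Hecke operators used in \cite{Ma3}. Masses of tubes were bounded with Hecke operators by Bourgain and Lindenstrauss \cite{BL} and by Silberman and Venkatesh \cite{SV2}. Amplification was combined with microlocal cutoffs in rank one by Hou and Huang \cite{HH}, following \cite{Ma1}. In \cite{Ma3,SV2} the amplifier is so short that all Hecke returns to the tube lie in one rational torus. Our amplifier is much longer, so that there are many returns, and we count them. In a division algebra they are well spaced, because the difference of two of them has nonzero reduced norm. For $M_3(\Q)$ we view them as sublattices of a lattice of rank six.

To pass $1/2$ we also need a gain when $\kappa\sim1$. The test functions that arise are spread along the level curves of $\mu$. We show that, for most Hecke translates of $E$, only a short arc of each level curve can interact with the translate. The main exception is a translate that nearly crosses $E$. These are handled by a Hilbert--Schmidt estimate.

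Section \ref{amplifier} contains the amplification inequality. In Section \ref{flats} we deduce Theorem \ref{main} from three propositions, which are proved in Sections \ref{split}--\ref{curves}.

\section{Notation}\label{notation}

Implied constants may depend on $X$, $B^*$, $\Omega$ and $\epsilon$, and $A\sim B$ means $A\ll B\ll A$. We assume that $t$ is large and put $\delta=t^{-1/2}$. We fix a sufficiently small $c>0$. The constants in error terms such as $O(c)$ and $O(c\kappa)$ are independent of $c$, as are the quantities they are compared with. Other constants may depend on $c$.

We use freely that a semialgebraic set of bounded complexity has $O(1)$ components \cite{BCR}. In particular, an algebraic curve of bounded degree has length $O(r)$ in a ball of radius $r$.

\subsection{Algebras and adelic groups}

Let $\nr$ be the reduced norm of $D$, let $\bG$ be $D^\times$ modulo its centre, and let $R$ be a maximal order. Let $S_f$ be a finite set of primes containing the ramified ones, and identify $R_p$ with $M_3(\Z_p)$ for $p\notin S_f$. Let $K_f=\prod K_p$, where $K_p\subseteq R_p^\times$ is open and equal to $R_p^\times$ for $p\notin S_f$. We identify $\bG(\R)$ with $G=SL_3(\R)$, and put
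\[
K=SO(3),\qquad \widetilde X=\bG(\Q)\backslash\bG(\A)/K_f,\qquad X=\widetilde X/K.
\]
When $D=M_3(\Q)$ we take $R=M_3(\Z)$.

Suppose $\gamma\in D^\times$ lies in $R_p^\times$ for all $p\in S_f$. Its \emph{height} $h(\gamma)$ is the least positive integer whose product with every minor of $\gamma\in GL_3(\Q_p)$ is integral, for all $p\notin S_f$. The Cauchy--Binet formula gives $h(\gamma\gamma')\le h(\gamma)h(\gamma')$.

\subsection{Lie groups and algebras}

Let $A\subset G$ be the positive diagonal subgroup, $\ga$ its Lie algebra, and $\gm$ the space of matrices with zero diagonal. We identify $\ga^*$ with $\ga$ by the trace form, so $\lambda$ is a diagonal matrix with distinct entries. All norms are Euclidean, $o\in S$ is the base point, and $(gf)(x)=f(g^{-1}x)$. For a symmetric matrix $Q$, we write $Q^d$ for its diagonal part and $Q^o=(Q_{23},Q_{13},Q_{12})$.

After replacing $R$ and $K_f$ by conjugates, we may assume that $E$ lies in the identity component of $X$. Covering $E$ by small balls, it suffices to bound
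\[
\int_{\|H\|\le c}|\psi(g_0e^H)|^2dH
\]
for $g_0$ in a compact subset of $G$. We regard a function $F$ on $\widetilde X$ as the function $g\mapsto F(g_0g)$ on $G$. Accordingly, for $\gamma\in D^\times$ we put $\bar\gamma=\nr(\gamma)^{-1/3}g_0^{-1}\gamma g_0\in G$.

\subsection{Hecke operators}

For $p\notin S_f$, let $T_p(n_1,n_2,n_3)$ be the operator on $L^2(\widetilde X)$ given by the double coset of $\diag(p^{n_1},p^{n_2},p^{n_3})$. The form $\psi$ is an eigenfunction of all of these. We put
\[
V_p=p^{-1}T_p(1,0,0),\qquad W_p=p^{-2}T_p(1,0,-1),\qquad U_p=p^{-4}T_p(2,0,-2).
\]

\section{A majorant and an amplifier}\label{amplifier}

We first replace $\psi$ by a nonnegative function $\Phi$ to which amplification still applies. The use of a Sobolev norm to do this goes back to Bernstein and Reznikov \cite{BR}. Define the tube
\[
\cT=\{\exp(H+\delta Y): H\in\ga,\ Y\in\gm,\ \|H\|,\|Y\|\le c\},
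\]
which has volume $\sim\delta^6$.

\begin{lemma}\label{majorant}
Fix $C>0$. There are functions $\phi$ and $\Phi\ge0$ on $\widetilde X$ with the following properties.
\begin{enumerate}
\item[(a)] $\psi(y)=C_t\int_K\phi(yk)\,dk$, where $C_t\ll\delta^{-3/2}$.
\item[(b)] Let $H\in\ga$ and $Y\in\gm$ have norm at most $C$. Each derivative in $(H,Y)$ of $e^{-it\lambda(H)}\phi(y\exp(H+\delta Y))$ is $\ll\Phi(yb)$, for every $b\in\cT$.
\item[(c)] $\|\Phi\|_2\ll1$, and if $T=T_p(n_1,n_2,n_3)$ has eigenvalue $\tau$ on $\psi$, then $|\tau|\Phi\le T\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The spherical unitary principal series $\pi$ with parameter $t\lambda$ is irreducible \cite{Ko}. There is therefore an equivariant isometry $\iota:\pi\to L^2(\widetilde X)$ taking a spherical vector $F_0$ to $\psi$. Its image consists of Hecke eigenfunctions with the eigenvalues of $\psi$. We realise $\pi$ on $L^2(\overline N)$, where $\overline N$ is the lower unipotent group. For $u\in C_c^\infty(\operatorname{Lie}\overline N)$, define $F_u\in\pi$ by $F_u(\exp\delta z)=\delta^{-3/2}u(z)$.

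Write
\[
\exp(\delta z)\exp(H+\delta Y)=n\,e^{H'}\exp(\delta z'),
\]
with $n$ upper unipotent. Then $H'$ and $\delta z'$ are analytic in $(\delta z,\delta Y,H)$, and equal $H$ and $0$ when $z=Y=0$. The function $H'$ has no linear term in $(\delta z,\delta Y)$, because it is invariant under conjugation by diagonal sign matrices. Hence $t(H'-H)$ and $z'$ have bounded derivatives in $(z,H,Y)$. The same holds for the inverse of $z\mapsto z'$. It follows that
\begin{equation}\label{action}
\pi(\exp(H+\delta Y))F_u=e^{it\lambda(H)}F_{u'},
\end{equation}
where $u'$ has bounded support and bounded derivatives in $(z,H,Y)$ whenever $u$ has bounded support and derivatives.

The Iwasawa $\ga$-coordinate vanishes to second order at the identity of $\overline N$. So if $\chi\ge0$ is a fixed bump function, $u(z)=\chi(z)F_0(\exp\delta z)$ has bounded derivatives, and $\langle F_u,F_0\rangle\sim\delta^{3/2}$. Put $\phi=\iota(F_u)$. Projecting $F_u$ to the line of $K$-fixed vectors gives (a).

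Let $\Phi(y)$ be the supremum of $|\iota(F_u)(y)|$ over smooth $u$ supported in a large fixed ball, with Sobolev norm $\|u\|_{H^2}\le1$. Applying \eqref{action} to $\exp(H+\delta Y)$ and then to $b^{-1}$ gives (b). For a suitable orthonormal basis $\{u_n\}$ of the Sobolev space, $\Phi^2=\sum|\iota(F_{u_n})|^2$. The inclusion of $H^2$ in $L^2$ on a three-dimensional ball is Hilbert--Schmidt, so $\|\Phi\|_2^2\ll\sum\|u_n\|_2^2\ll1$. The last assertion of (c) is the triangle inequality.
\end{proof}

For $P\ge1$ define two subsets of $G$, both closed under inversion:
\begin{align*}
\Gamma_1&=\{\bar\gamma:\ 1/2\le\nr(\gamma)\le2,\ h(\gamma^{\pm1})\le2P\},\\
\Gamma_2&=\{\bar\gamma:\ \nr(\gamma)=1,\ h(\gamma^{\pm1})\le4P^2\}.
\end{align*}
Let $\nu$ be the sum of $P^{-4}$ times counting measure on $\Gamma_1$ and $P^{-6}$ times counting measure on $\Gamma_2$.

\begin{prop}\label{amp}
If $f\ge0$ is supported in a fixed compact subset of $G$, then
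\[
\langle f,\Phi\rangle^2\ll P^\epsilon\Big(P^{-1}\|f\|_2^2+\int\langle f,\gamma f\rangle\,d\nu(\gamma)\Big).
\]
\end{prop}

\begin{proof}
We may assume $P$ is large. The Satake transform of $p^{n_3-n_1}T_p(n_1,n_2,n_3)$ is a Hall--Littlewood polynomial with parameter $1/p$ \cite[Ch.~V]{Mac}. This gives
\[
W_p=V_pV_p^*-(1+p^{-1}+p^{-2}),
\]
as in \cite{Ma3}. It also shows that $U_p-(V_pV_p^*)^2$ is a polynomial in $V_p,V_p^*$ of degree at most three with bounded coefficients. Since $V_p$ is normal, the spectral theorem gives the operator inequality
\begin{equation}\label{absorb}
W_p^2\le2U_p+O(1).
\end{equation}

For each $p$, one of $V_p$ and $W_p$ has eigenvalue of modulus at least $1/2$ on $\psi$. The same choice works for $\gg P^{1-\epsilon}$ primes in $[P,2P]$; let $T$ be the sum of the chosen operators over these primes. Let $\tilde f$ be the push-forward of $f$ to $\widetilde X$. Lemma \ref{majorant}(c) gives
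\[
P^{1-\epsilon}\langle f,\Phi\rangle\ll\langle\tilde f,T\Phi\rangle\ll\langle TT^*\tilde f,\tilde f\rangle^{1/2}.
\]
We expand $TT^*$, apply \eqref{absorb}, and unfold. Multiples of the identity contribute $\ll P\|f\|_2^2$. The operators $V_pV_q^*$ with $p\ne q$, and $W_p$, contribute elements of $\Gamma_1$ with weight $\ll P^{-2}$. The operators $W_pW_q$ with $p\neq q$, and $U_p$, contribute elements of $\Gamma_2$ with weight $\ll P^{-4}$. Here we have scaled each element of $\bG(\Q)$ by $\Q^\times$ so that it lies in the stated double cosets, is a unit at all other primes, and has positive norm. Each element occurs $O(1)$ times, and the result follows.
\end{proof}

\section{Amplification along flats}\label{flats}

\subsection{Decomposing $\psi$}

For $k\in K$ put $\xi=k\lambda k^{-1}$, $\mu=\xi^d$ and $x=\xi^o$. Divide $K$ into three parts according to which $|x_i|$ is largest. After multiplying $g_0$ by a signed permutation matrix, we may consider the part where this is $|x_1|$. Divide it further by the conditions
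\[
\kappa/2<\max(|x_1|,\delta)\le\kappa,\qquad \rho/2<\max(|x_2|,|x_3|,\delta)\le\rho,
\]
where $\rho\le\kappa\ll1$ are of the form $2^n\delta$, $n\ge0$. Let $\cB$ be the set of $g\in G$ with
\[
g_{ii}=1+O(c),\qquad g_{23},g_{32}=O(c\kappa),\qquad g_{12},g_{21},g_{13},g_{31}=O(c\rho).
\]
Sets of this shape are stable under products and inverses after enlarging the constants, which we do without comment.

As $\lambda$ is regular, for every diagonal matrix $H$ we have
\begin{equation}\label{offdiag}
\|(k^{-1}Hk)^o\|\sim\|[H,\xi]\|.
\end{equation}
Taking $H$ to be a diagonal matrix unit shows that the rows of $k$ are within $O(\rho)$, $O(\kappa)$, $O(\kappa)$ of coordinate axes. Thus $k=re^Yw$, where $r$ is a rotation by $O(\kappa)$ about the first axis, $\|Y\|\ll\rho$, and $w$ is a signed permutation. We subdivide each of our sets into $O(1)$ \emph{pieces} $\cK$ on which $w$ is fixed, and $r$ and $Y$ vary by at most $c\kappa$ and $c\rho$. Then
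\begin{equation}\label{piece}
\cK\cK^{-1}\subseteq\cB,\qquad k\cT\cT^{-1}k^{-1}\subseteq\cB\quad(k\in\cK).
\end{equation}
There are $O(\log^2t)$ pieces. By Lemma \ref{majorant}(a), it suffices to bound
\[
I(\cK)=\delta^{-3}\int_{\|H\|\le c}\Big|\int_\cK\phi(e^Hk)\,dk\Big|^2dH
\]
for each of them.

\subsection{Three propositions}

For $g\in\cB$, the space $\{gQg^T: Q\text{ diagonal}\}$ is the graph $Q^o=\cL_g(Q^d)$ of a linear map $\cL_g$, which depends only on $gA$. Put
\[
n_g(Q)=Q^o-\cL_g(Q^d),\qquad v(g)=\cL_g(1),\qquad \omega_g=\det\big(v(g),n_g(\xi),n_g(\xi^2)\big).
\]
The vector $v(g)$ measures the distance from $o$ to the flat $gAo$, and $\omega_g$ vanishes when this flat meets $kAo$. For fixed $\mu$ we regard $\xi$ and $\omega_g$ as functions of $x$. When $\rho>\delta$, let $\ell_\mu$ be the curve of $x\in\R^3$ for which $\xi$ is conjugate to $\lambda$ and
\[
\kappa/2\le|x_1|\le\kappa,\qquad \rho/2\le\max(|x_2|,|x_3|)\le\rho.
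\]
As $\|x\|$ is constant on $\ell_\mu$, the coordinate $|x_1|$ varies by $O(\rho)$ there, and $\ell_\mu$ has length $O(\rho)$. With a large constant $C_0$, define
\[
w_\mu(g)=\rho^{-1}\operatorname{length}\{x\in\ell_\mu:|\omega_g(x)|\le C_0\delta\kappa\rho\}\ll1.
\]

The first proposition reduces $I(\cK)$ to inner products with $\Phi$.

\begin{prop}\label{packets}
There are functions $f_\theta\ge0$, supported in a fixed compact subset of $G$ and indexed by pairs $\theta=(H,j)$ with $H\in\ga$, $H=O(c)$, such that
\begin{equation}\label{packetbd}
I(\cK)\ll\frac t\kappa\sum_\theta\langle f_\theta,\Phi\rangle^2.
\end{equation}
For all $\gamma\in G$ they satisfy the following, where $\theta'=(H',j')$.
\begin{enumerate}
\item[(a)] $\sum_{\theta'}\langle f_\theta,\gamma f_{\theta'}\rangle\ll1$, and the sum vanishes unless $\gamma\in\cB$.
\item[(b)] If $\rho>\delta$, this sum is $\ll$ the average of $w_\mu(e^{-H}\gamma)$ over a set of $\mu$ depending only on $\theta$.
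\item[(c)] If $\rho>\delta$ and $\langle f_\theta,\gamma f_{\theta'}\rangle\neq0$, then $d(e^Ho,\gamma e^{H'}o)\ll(\|v(e^{-H}\gamma)\|+\delta)/\rho$.
\end{enumerate}
\end{prop}

The second counts Hecke returns for the matrix algebra.

\begin{prop}\label{splitcount}
If $D=M_3(\Q)$ and $P=1+\kappa^{-1}$, then $\nu(\cB)\ll P^{-1+\epsilon}$.
\end{prop}

The third says that $w_\mu$ is usually small. Put $s=P^{-4/3}$. We call $\cE\subseteq\cB$ \emph{$d$-thin} if, for both $r=s$ and $r=s^{1/2}$, it is covered by
\[
\ll r^{-2}(1+\kappa/r)^2(1+\rho/r)^d
\]
balls of radius $r$. Thus $\cB$ itself is $4$-thin.

\begin{prop}\label{level}
Suppose $C_0\delta\le s\le\rho$. The set where $\|v(g)\|\le s$ is $1$-thin. For each $\mu$ there are a $2$-thin set $\cE_2$ and a $0$-thin set $\cE_0$ such that
\begin{align}
w_\mu(g)&\ll(\delta/s)^{1/2}&&(g\notin\cE_2),\label{w2}\\
w_\mu(g)&\ll\rho^{-1}\Big(\frac{\delta\rho}{s^2\|v(g)\|}\Big)^{1/10}&&(g\notin\cE_0,\ v(g)\ne0).\label{w0}
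\end{align}
\end{prop}

Thin sets are useful because of the following spacing estimate. Put $\cM=s^{3/4}+s^{1/2}\kappa^2$.

\begin{lemma}\label{spacing}
Suppose $D$ is a division algebra. A ball of radius $s$ in $\cB$ contains $O(1)$ elements of $\Gamma_2$, and a ball of radius $s^{1/2}$ contains $O(s^{-1/2})$ elements of $\Gamma_1$. If $\cE$ is $d$-thin and $H=O(c)$, then
\[
\nu(e^H\cE)\ll\cM+s^{1/2-d}\kappa^2\rho^d.
\]
\end{lemma}

\begin{proof}
Let $\gamma\ne\gamma'$ be in $D^\times$. The determinant of a difference of matrices is a signed sum of products of a minor of each. So $\nr(\gamma-\gamma')$ is a nonzero multiple of $1/h(\gamma)h(\gamma')$, and
\[
\|\gamma-\gamma'\|\gg(h(\gamma)h(\gamma'))^{-1/3}.
\]
This is $\gg s$ for $\Gamma_2$ and $\gg s^{1/2}$ for $\Gamma_1$. The first two claims follow, the factor $s^{-1/2}$ accounting for the variation of $\nr(\gamma)$.

The weights of $\Gamma_2$ and $\Gamma_1$ in $\nu$ are $s^{9/2}$ and $s^3$. Using $\rho\le\kappa$, their contributions to $\nu(e^H\cE)$ are respectively
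\[
\ll s^{5/2}+s^{1/2}\kappa^2+s^{1/2-d}\kappa^2\rho^d
\quad\text{and}\quad
\ll s^{3/2}+s^{1/2}\kappa^2+s^{1/2-d/2}\kappa^2\rho^d.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\cN$ be the operator norm of the symmetric nonnegative matrix with entries $\int\langle f_\theta,\gamma f_{\theta'}\rangle d\nu(\gamma)$. Apply Proposition \ref{amp} to $f=\sum\alpha_\theta f_\theta$, where $\alpha_\theta\ge0$ and $\sum\alpha_\theta^2=1$. Proposition \ref{packets}(a) and Schur's test give $\|f\|_2\ll1$ and $\cN\ll\nu(\cB)$. By duality and \eqref{packetbd},
\begin{equation}\label{master}
I(\cK)\ll P^\epsilon\,\frac t\kappa\,(P^{-1}+\cN).
\end{equation}
If $D=M_3(\Q)$, Proposition \ref{splitcount} now gives $I(\cK)\ll t^{1+\epsilon}$, as required.

Suppose that $D$ is a division algebra. Choose $P$ so that
\[
s=\min(\kappa^{4/3}\delta^{4a/3},\delta^{2a}),\qquad a=1/46.
\]
Then $P^{-1}\le\cM\ll\kappa\delta^a$. We shall prove that $\cN\ll\kappa\delta^a$. By \eqref{master} this gives $I(\cK)\ll t^{1-1/92+\epsilon}$, which is the theorem.

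If $\rho\le s$, then $\cB$ is $0$-thin and $\cN\ll\cM$. If $s\le C_0\delta$, then Lemma \ref{spacing} with $d=4$ gives $\cN\ll\cM+\cN_1$, where
\[
\cN_1=s^{-4}\kappa^6\delta^{1/2}.
\]
We may therefore assume $C_0\delta\le s\le\rho$. If $\kappa\le\delta^{3a}$, we bound the row sums by Proposition \ref{packets}(b), using \eqref{w2} off $\cE_2$ and $w_\mu\ll1$ on it. Lemma \ref{spacing} gives
\[
\cN\ll\cM+\cN_1+\cN_2,\qquad \cN_2=s^{-3/2}\kappa^4.
\]

Now let $\kappa>\delta^{3a}$, so that $s^8\ge\delta^{64/69}$. Call a triple $(H,\gamma,H')$ \emph{close} if $d(e^Ho,\gamma e^{H'}o)\le c_1s^7$, where $c_1$ is a small constant, and \emph{far} otherwise. We split the matrix into two symmetric parts accordingly.

\medskip\noindent\emph{Far triples.}
By Proposition \ref{packets}(c), these have $\|v(g)\|\gg\rho s^7$, where $g=e^{-H}\gamma$. We again bound row sums by Proposition \ref{packets}(b) and Lemma \ref{spacing}. The $g$ that lie outside $\cE_2$ or inside $\cE_0$ contribute $\ll\cM+\cN_1$. For the others we use \eqref{w0} and $w_\mu\ll1$. Those with $\|v(g)\|\ge s$ contribute
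\[
\ll\cM+s^{-3/2}\kappa^2\rho^2\cdot\rho^{-1}(\delta/s^3)^{1/10}\ll\cM+\cN_3,\qquad\cN_3=s^{-9/5}\kappa^3\delta^{1/10}.
\]
Those with $\|v(g)\|\le s$ lie in a $1$-thin set, and contribute
\[
\ll\cM+s^{-1/2}\kappa^2\rho\min\big(1,\rho^{-1}(\delta/s^9)^{1/10}\big)\ll\cM+\min(\cN_4,\cN_5),
\]
where $\cN_4=s^{-1/2}\kappa^3$ and $\cN_5=s^{-7/5}\kappa^2\delta^{1/10}$.

\medskip\noindent\emph{Close triples.}
Consider those $\gamma\in\cB$ for which, for some $i$, the off-diagonal entries in row $i$ and column $i$ are all $O(s)$. They form a $0$-thin set, and so contribute $\ll\cM$. We discard them.

For any other $\gamma$, suppose that $(H,\gamma,H')$ and $(J,\gamma,J')$ are both close. Then $e^{-H}\gamma e^{H'}=k+O(c_1s^7)$, with $k\in K$ near the identity, and
\[
ke^{2(J'-H')}-e^{2(J-H)}k=O(c_1s^7).
\]
The diagonal entries of this relation give $J'-H'=J-H+O(c_1s^7)$. The other entries then give $|k_{il}|\,|(J-H)_i-(J-H)_l|\ll c_1s^7$. Two of the three differences here are $\gg\|J-H\|$. As $\gamma$ was not discarded, we must have $\|J-H\|\ll c_1s^6$. Let $I_\gamma$ and $I'_\gamma$ be the sets of $H$ and $H'$ occurring in close triples with $\gamma$. We have shown that
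\begin{equation}\label{close}
d(e^Ho,\gamma e^{H'}o)\ll c_1s^6\qquad\text{for all }H\in I_\gamma,\ H'\in I'_\gamma.
\end{equation}

We claim that, given $H$ and $H'$, at most one element of each $\Gamma_i\cap\cB$ satisfies \eqref{close}. Suppose $\bar\gamma_1$ and $\bar\gamma_2$ do, and let $z^3-a_1z^2+a_2z-a_3$ be the reduced characteristic polynomial of $\beta=\gamma_1^{-1}\gamma_2\in D^\times$. Each $a_j$ lies in $h(\beta)^{-1}\Z$. Also $\beta$ is conjugate to a matrix within $O(c_1s^6)$ of a scalar times a rotation by a small angle. Therefore $a_1\ne0$ and
\[
a_2=a_3^{1/3}a_1+O(c_1s^6).
\]
For $\Gamma_1$ we have $h(\beta)^4\ll s^{-6}$, so $a_2^3=a_3a_1^3$ if $c_1$ is small. For $\Gamma_2$ we have $a_3=1$ and $h(\beta)\ll s^{-3}$, so $a_2=a_1$. In both cases $a_2/a_1$ is a rational root of the polynomial. Since $D$ is a division algebra, $\beta$ is scalar, which proves the claim.

For a set $I$, write $\alpha(I)=\sum_{H\in I}\sum_j\alpha_{(H,j)}^2$. By Schur's test, the close triples with a given $\gamma$ contribute $\ll\alpha(I_\gamma)^{1/2}\alpha(I'_\gamma)^{1/2}$ to $\langle f,\gamma f\rangle$. By the claim, $\sum_{\gamma\in\Gamma_i}\alpha(I_\gamma)\alpha(I'_\gamma)\le1$. Cauchy--Schwarz and Lemma \ref{spacing} now bound the total by
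\[
s^3|\Gamma_1\cap\cB|^{1/2}+s^{9/2}|\Gamma_2\cap\cB|^{1/2}\ll s^3s^{-9/4}+s^{9/2}s^{-4}\kappa^3\ll\cM.
\]

\medskip\noindent\emph{Conclusion.}
Write $\kappa=\delta^{ay}$, so that $y\le46$. For $y\ge1/2$ we have $s=\delta^{4a(y+1)/3}$ and $\cN_i=\kappa\delta^a\cdot\delta^{ae_i}$, where
\[
e_1=\frac{50-y}3,\quad e_2=y-3,\quad e_3=\frac{6-2y}5,\quad e_4=\frac{4y-5}3,\quad e_5=\frac{26-13y}{15}.
\]
We used $\cN_2$ only for $y\ge3$ and $\cN_3$ only for $y<3$, and one of $e_4,e_5$ is always positive. For $y\le1/2$ we have $s=\delta^{2a}$. Then $\cN_1$, $\cN_3$ and $\cN_5$ are $\ll\kappa\delta^{15a}$, $\kappa\delta^a$ and $\kappa\delta^{9a/5}$ respectively. In every case $\cN\ll\kappa\delta^a$.\qed

\section{Hecke returns for the matrix algebra}\label{split}

We prove Proposition \ref{splitcount}, and may assume that $P$ is large. We use Minkowski's second theorem, and the transference between the successive minima of a lattice and its dual \cite[Ch.~VIII]{Ca}.

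For a lattice $\Lambda\subset\R^6$ with minima $m_1\le\dots\le m_6$, put $d_i=m_1\cdots m_i$ and $d_0=1$. Let $N(\Lambda,M)$ be the number of primitive sublattices of rank three and covolume at most $M$. Such counts go back to Schmidt \cite{Sc}; see \cite{Ki} for asymptotic formulae. We need a uniform upper bound.

\begin{lemma}\label{sublattices}
If $m_1\gg1$ and $M\ge1$, then
\[
N(\Lambda,M)\ll1+M^\epsilon\sum_{i=0}^2\sum_{b=4}^6T_{i,b},\qquad T_{i,b}=\frac{M^{b-i}}{d_i^{\,b-3}d_b^{\,3-i}}.
\]
\end{lemma}

\begin{proof}
The number of points of $\Lambda$ of norm $\ll U$ is $\ll n(U)=\max_iU^i/d_i$. A primitive sublattice is determined by vectors $b_1,b_2,b_3$ attaining its minima $U_1\le U_2\le U_3$, and $U_1U_2U_3\ll M$. The vector $b_2$ matters only modulo $b_1$, and each class has $\gg U_2/U_1$ representatives of norm $\ll U_2$. Likewise each class of $b_3$ modulo $b_1,b_2$ has $\gg U_3^2/U_1U_2$ representatives of norm $\ll U_3$. The number of sublattices with minima of given dyadic sizes is therefore
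\[
\ll\Xi=n(U_1)n(U_2)n(U_3)U_1^2/U_3^2.
\]
As each $T_{i,b}$ increases with $M$, it suffices to show $\Xi\le\max T_{i,b}$ when $U_1U_2U_3=M$.

At most one sublattice has $U_3<m_4$. We assume $U_3\ge m_4$, and take $b\ge4$ with $n(U_3)=U_3^b/d_b$. If $U_1<m_2$ or $U_2<m_3$, primitivity forces $U_1=m_1$. This leaves two cases. In each, $\log\Xi$ is a convex function of the $\log U_i$, so we need only check the vertices of the region.

\emph{Case 1: $U_1=m_1$ and $U_2\ge m_2$.} If $U_2=m_2$, then $\Xi=T_{2,b}$. If $U_2=U_3$, then $\Xi=T_{1,b}$. If $U_3=m_4$, then $\Xi$ is $T_{2,4}$ or $T_{1,4}$, according as $U_2\le m_3$ or not.

\emph{Case 2: $U_1\ge m_2$ and $U_2\ge m_3$.} If $b=4$, which includes the vertices with $U_3=m_4$, then
\[
n(U_1)\le U_1^2U_2U_3/d_4,\qquad n(U_2)\le U_2^3U_3/d_4,
\]
so $\Xi\le T_{0,4}$. If $b\ge5$ and $U_2=m_3$, then
\[
\Xi=\frac{M^{b-2}U_1^{6-b}m_3^{4-b}}{d_2^2d_b}\le\frac{M^{b-2}m_3^{10-2b}}{d_2^2d_b}\le T_{2,b}.
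\]
The remaining vertices have $U_2=U_3$. If $U_1=U_2$, then $\Xi=T_{0,b}$. If $U_1=m_2$, then $\Xi=M^{b-1}m_2^{4-b}/(m_1d_b^2)\le T_{1,b}$.
\end{proof}

For a diagonal matrix $z$ with entries $z_i\in[1/4,4]$, define
\[
\Lambda_z=\{(u,P(ug_0zg_0^{-1}-w)):u,w\in\Z^3\}.
\]
This lattice has covolume $P^3$, and $m_1\gg1$. Below, $dz$ denotes area on a surface $\det z=\text{const}$, and the bounds are uniform in the constant.

\begin{lemma}\label{nondiv}
We have $\int m_1(\Lambda_z)^{-3}dz\ll P^{-1}$ and $\int d_2(\Lambda_z)^{-3}dz\ll P^{-2+\epsilon}$.
\end{lemma}

\begin{proof}
We multiply by $g_0$, so that $u$ and $w$ lie in $\Z^3g_0$. A nonzero vector of norm $\ll U\le P^{2/3}$ satisfies
\[
1\ll\|u\|\ll U,\qquad |w_i-z_iu_i|\ll U/P.
\]
By symmetry we may assume that $u_1$ is the largest coordinate of $u$. Put $m(u)=\max(|u_2|,|u_3|)$. A given pair $(u,w)$ confines $z_1$ to an interval of length $\ll U/(P\|u\|)$. It confines one of $z_2,z_3$ to an interval of length $\ll U/(Pm(u))$. For $m\ge1$, there are $\ll(Ym^2)^2$ pairs with $\|u\|\sim Y$ and $m(u)\le m$.

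Summing dyadically, pairs with $m(u)\ge1$ account for a set of $z$ of area $\ll U^6P^{-2}$. The other pairs account for area $\ll U^2P^{-1}$. Summing over dyadic $U\le P^{1/3}$ gives the first bound.

For the second, it suffices to show that the set where $m_1\sim U$ and $m_2\sim U'$ has area $\ll(UU')^3P^{-2}$ when $UU'\le P^{2/3}$. Let $(u,w)$ give a shortest vector, and let $c_2$ be a small constant. Pairs with $m(u)\ge1$ contribute $\ll U^6P^{-2}$ as before. Pairs with $c_2/U'\le m(u)\le1$ contribute $\ll U^3U'P^{-2}$.

Suppose $m(u)<c_2/U'$, and fix $(u,w)$ and $z_1$. These choices have total measure $\ll U^2/P$, so we must show that $z_2$ lies in a set of measure $\ll UU'^3/P$. For each admissible $z_2$, there are $\gg U'/U$ pairs $(u',w')$ independent of $(u,w)$ that give vectors of norm $\ll U'$.

None of these has $u'=\vartheta u$ with $\vartheta\in\Q$. If one did, $\vartheta$ would have denominator $\ll\|u\|$, and
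\[
\|u\|^{-1}\ll\|w'-\vartheta w\|\ll U'/P+UU'/(P\|u\|),
\]
contradicting $UU'\le P^{2/3}$. Hence $\|u\times u'\|\gg1$, which forces $m(u')\gg1/U$.

Each pair $(u',w')$ confines $z_2$ to an interval of length $\ll U'/(Pm(u'))$. The point $w'$ lies within $O(1)$ of the curve $z_2\mapsto u'z$, which has length $\ll m(u')$. So there are $\ll U'm^3$ pairs with $m(u')\sim m\ge1$, and $\ll U'$ pairs with $m(u')\le1$. The total length of the intervals is $\ll U'^4/P$. Dividing by the multiplicity $U'/U$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{splitcount}]
The lattice $P\Lambda_z^*$ is isometric to the lattice formed in the same way from $(g_0^T)^{-1}$. We mark its minima with a star. Then Lemma \ref{nondiv} holds for them as well, and transference gives $d_b\sim P^{b-3}d^*_{6-b}$. Put $m=\min(m_1,m_1^*)$ and $d=\min(d_2,d_2^*)$, so that $d\ge m^2\gg1$. Substituting in Lemma \ref{sublattices}, we obtain for fixed $C$
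\begin{align*}
N(\Lambda_z,CP^2)&\ll P^\epsilon(P^3+P^4m^{-3}+P^5d^{-3}),\\
N(\Lambda_z,CP)&\ll P^\epsilon(1+Pd^{-2})\ll P^\epsilon(1+P^2d^{-3}).
\end{align*}
By Lemma \ref{nondiv}, the integrals of these against $dz$ are $\ll P^{3+\epsilon}$ and $\ll P^\epsilon$.

If $\gamma=g_0zg_0^{-1}+O(1/P)$, the integral pairs $(u,w)$ with $w=u\gamma$ form a primitive sublattice of $\Lambda_z$ of rank three. It determines $\gamma$. Its covolume is $\sim h(\gamma)$, since the vectors $u$ that occur form a subgroup of index $h(\gamma)$ in $\Z^3$. For $\bar\gamma\in\Gamma_i\cap\cB$, this happens for a ball of $z$ of radius $\gg1/P$. Integrating over $\det z=1$ gives $|\Gamma_2\cap\cB|\ll P^2\cdot P^{3+\epsilon}$. Integrating over all $z$ gives $|\Gamma_1\cap\cB|\ll P^3\cdot P^\epsilon$. The proposition follows.
\end{proof}

\section{Wave packets}\label{wave}

In this section we prove Proposition \ref{packets}. Put
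\[
q=(\xi^2)^o=(x_2x_3-\mu_1x_1,\ x_1x_3-\mu_2x_2,\ x_1x_2-\mu_3x_3),\qquad Z=x\times q.
\]
The vectors $x$ and $q$ are the gradients in $x$ of $\frac14\tr\xi^2$ and $\frac16\tr\xi^3$. So $Z$ is tangent to $\ell_\mu$. By the coarea formula, the image of $dk$ under $k\mapsto\xi$ is a bounded multiple of
\begin{equation}\label{coarea}
\|Z\|^{-1}\,d\ell\,d\mu,
\end{equation}
where $d\ell$ is arc length on the level curves of $\mu$.

\begin{lemma}\label{speed}
If $\xi$ is real symmetric and conjugate to $\lambda$, then $\|Z\|$ is $\gg$ the product of the two largest $|x_i|$. In particular $\|Z\|\sim\kappa\rho$ on $\ell_\mu$.
\end{lemma}

\begin{proof}
We may assume $x\ne0$. Write $q=\vartheta x+e$ with $e\perp x$, so that $\vartheta\ll1$ and $\|e\|=\|Z\|/\|x\|$. We may assume $\|e\|$ is small. The matrix $\xi^2-\vartheta\xi$ commutes with $\xi$ and has off-diagonal part $e$. It is at distance $\gg1$ from the scalars, because $\lambda$ is regular. Its diagonal part $Q$ therefore has $[Q,\xi]\ll\|e\|$, and two of the three differences $Q_i-Q_l$ are $\gg1$. So two of the $x_i$ are $\ll\|e\|$. The upper bound on $\ell_\mu$ is clear from the formula for $q$.
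\end{proof}

It is convenient to rescale. For $y\in\R^3$ put $\tilde y=(y_1/\kappa,y_2/\rho,y_3/\rho)$. On $\ell_\mu$, the vectors $\tilde x$ and $\tilde q$ are bounded, and
\begin{equation}\label{Zsharp}
Z^\sharp:=\tilde x\times\tilde q=\Big(\frac{Z_1}{\rho^2},\frac{Z_2}{\kappa\rho},\frac{Z_3}{\kappa\rho}\Big)\quad\text{satisfies}\quad\|Z^\sharp\|\sim1.
\end{equation}

Represent $gA$, for $g\in\cB$, by the matrix with unit diagonal obtained by scaling the columns of $g$. Let $\tilde g\in\R^6$ be its off-diagonal entries, divided by $\kappa$ or $\rho$ as in the definition of $\cB$. Then $\tilde g=O(c)$. For diagonal $Q$ and $\{i,j,l\}=\{1,2,3\}$ we have $(gQg^T)_{ij}=g_{ij}Q_j+g_{ji}Q_i+g_{il}g_{jl}Q_l$. It follows that $\tilde\cL_g$ is a rational function of $\tilde g$ with bounded derivatives, and
\begin{equation}\label{linear}
\tilde\cL_g(Q)_{ij}=\tilde g_{ij}Q_j+\tilde g_{ji}Q_i+O(\|\tilde g\|^2\|Q\|).
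\end{equation}
In particular,
\begin{equation}\label{columns}
\tilde v(g)=O(c),\qquad \tilde n_g(\xi)=\tilde x+O(c),\qquad \tilde n_g(\xi^2)=\tilde q+O(c).
\end{equation}

\begin{proof}[Proof of Proposition \ref{packets}]
Let $H_1=\diag(2,-1,-1)$ and $H_2=\diag(0,1,-1)$. On $\cK$ we have $[H_1,\xi]\ll\rho$ and $[H_2,\xi]\ll\kappa$. We let $H$ run over the points of size $O(c)$ in the grid $(c\delta/\rho)\Z H_1+(c\delta/\kappa)\Z H_2$. For $j\in\Z^2$, let $\cK_j$ be the set of $k\in\cK$ with
\[
\mu(H_1)\in\delta\rho\,[j_1,j_1+1),\qquad\mu(H_2)\in\delta\kappa\,[j_2,j_2+1).
\]
We claim that $\meas\cK_j\ll\delta^2\rho$. If $\rho>\delta$, this follows from \eqref{coarea} and Lemma \ref{speed}. If $\rho=\delta$, the identity $2\|x\|^2=\|\lambda\|^2-\|\mu\|^2$ shows that $x_1^2$ varies by $O(\delta\kappa)$ on $\cK_j$. Then $\mu$ and $x$ lie in $O(1)$ balls of radius $O(\delta)$: for $\mu$, this is because $\mu(H_1)$ and $\mu(H_2)$ vary by $O(\delta)$. The claim follows.

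For $\theta=(H,j)$, define
\[
f_\theta(g)=(\rho\delta^{11})^{-1/2}\meas\{k\in\cK_j:g\in e^Hk\cT\}.
\]
Thus, for any function $F$,
\begin{equation}\label{pairing}
\langle f_\theta,F\rangle=(\rho\delta^{11})^{-1/2}\int_{\cK_j}\int_\cT F(e^Hkb)\,db\,dk.
\end{equation}

Let $J=(\delta/\rho)\eta_1H_1+(\delta/\kappa)\eta_2H_2$ with $\|\eta\|\le1$. By \eqref{offdiag}, $k^{-1}Jk$ has off-diagonal part $O(\delta)$, and $\lambda$ takes the value $\mu(J)$ on its diagonal part. Lemma \ref{majorant}(b) therefore gives
\[
\phi(e^{H+J}k)=e^{it\mu(J)}A(k,\eta),\qquad\partial_\eta^nA(k,\eta)\ll_n\delta^{-6}\int_\cT\Phi(e^Hkb)\,db.
\]
For $k\in\cK_j$, the gradient of $t\mu(J)$ in $\eta$ is $j+O(1)$. We now insert a smooth cutoff in $\eta$ and expand $|\int_\cK\phi(e^{H+J}k)dk|^2$. Integrating by parts three times gains a factor $(1+\|j-j'\|)^{-3}$ on $\cK_j\times\cK_{j'}$. By Schur's test, the grid cell at $H$ contributes to $I(\cK)$
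\[
\ll\delta^{-3}\cdot\frac{\delta^2}{\kappa\rho}\sum_j\Big(\delta^{-6}\int_{\cK_j}\int_\cT\Phi(e^Hkb)\,db\,dk\Big)^2=\frac t\kappa\sum_j\langle f_{(H,j)},\Phi\rangle^2.
\]
This proves \eqref{packetbd}.

Next suppose that
\begin{equation}\label{meet}
e^Hkb=\gamma e^{H'}k'b',\qquad k,k'\in\cK,\quad b,b'\in\cT.
\end{equation}
Then $\gamma\in\cB$ by \eqref{piece}. Put $g=e^{-H}\gamma$ and $Q=ge^{2H'}g^T$. As $bb'^{-1}$ is within $O(\delta)$ of $A$, we have
\begin{equation}\label{poly}
Q=p_0+p_1\xi+p_2\xi^2+O(\delta),\qquad \xi=k\lambda k^{-1},
\end{equation}
for some $p\in\R^3$ with $\|p\|\sim1$.

When $\gamma=1$, \eqref{poly} gives $[H-H',\xi]\ll\delta$. The $(2,3)$ entry of this commutator bounds the $H_2$-coordinate of $H-H'$ by $O(\delta/\kappa)$. The other entries then bound the $H_1$-coordinate by $O(\delta/\rho)$. (These bounds are trivial when $\kappa=\delta$ or $\rho=\delta$ respectively.) If also $H=H'$, then $k'=k+O(\delta)$. So a point of $G$ lies in $e^Hk\cT$ for $O(1)$ values of $H$, each with a set of $k$ of measure $\ll\delta^3$. Hence $\sum_\theta f_\theta\ll(\rho\delta^5)^{-1/2}$. With \eqref{pairing}, this gives
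\begin{equation}\label{row}
\sum_{\theta'}\langle f_\theta,\gamma f_{\theta'}\rangle\ll\frac1{\delta^2\rho}\meas\{k\in\cK_j:\eqref{meet}\text{ is solvable}\},
\end{equation}
and (a) follows.

Finally, let $\rho>\delta$. Since $n_g(Q)=0$, \eqref{poly} gives
\[
-p_0v(g)+p_1n_g(\xi)+p_2n_g(\xi^2)=O(\delta).
\]
By \eqref{columns}, the $2\times2$ minors of the matrix defining $\omega_g$ are $O(\kappa\rho)$. Cramer's rule then gives $\omega_g\ll\delta\kappa\rho$. Combining this with \eqref{row} and \eqref{coarea} proves (b). By \eqref{Zsharp} and \eqref{columns}, the vectors $\tilde n_g(\xi)$ and $\tilde n_g(\xi^2)$ are uniformly independent. So $|p_1|+|p_2|\ll(\|v(g)\|+\delta)/\rho$. As $\det Q=1$, the same bound holds for $\|Q-1\|$, which proves (c).
\end{proof}

\section{Level curves}\label{curves}

It remains to prove Proposition \ref{level}. By \eqref{linear}, the functions $v_1,v_2,v_3,g_{23},g_{13},g_{12}$ are coordinates on $G/A$ near the identity. The set where $\|v\|\le s$ is therefore covered by $\ll r^{-2}(1+\kappa/r)(1+\rho/r)^2$ balls of radius $r\ge s$, and is $1$-thin. We prove \eqref{w2} and \eqref{w0} in turn.

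\subsection{Low order contact}

Parametrise $\ell_\mu$ by the flow $x'=Z/\kappa$. This has speed $\sim\rho$, so the total time is $O(1)$. Put $F=\omega_g/(\kappa\rho^2)$. Then $w_\mu(g)$ is comparable to the time spent in the set $|F|\le C_0\delta/\rho$. The function $F$ and its time derivatives are polynomials in $\tilde x$ with bounded coefficients.

We have $Z^\sharp\cdot\tilde x=0$. Differentiating gives
\[
(Z^\sharp)'\cdot\tilde x=-Z^\sharp\cdot\tilde x'=-\|Z\|^2/(\kappa\rho)^2,
\]
which has size $\sim1$. With \eqref{Zsharp}, this shows that $Z^\sharp$ and $(Z^\sharp)'$ are uniformly independent. By \eqref{linear} and \eqref{columns}, the Jacobian of $(F,F')$ with respect to $(\tilde g_{23},\tilde g_{13},\tilde g_{12})$ is $(Z^\sharp,(Z^\sharp)')+O(c)$. So $\ell_\mu$ is a union of $O(1)$ arcs, on each of which there is a pair $y$ of these coordinates such that $\partial(F,F')/\partial y$ is an $O(c)$ perturbation of a uniformly invertible matrix independent of $g$.

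For $0<\eta\le1$, let $\cE(\eta)$ be the set of $g$ such that $|F|,|F'|,|F''|\le\eta$ at some point of $\ell_\mu$. We claim that the corresponding $\tilde g$ are covered by $O(\eta^{-4})$ balls of radius $\eta$.

Fix one arc. Restrict the four coordinates other than $y$ to a cube of side $\eta$, and then freeze them at a point of the cube. At each time $\tau$, the equations $F=F'=0$ have a unique solution $y(\tau)=O(c)$. Differentiating them gives
\[
\|y'(\tau)\|\ll|F''(y(\tau),\tau)|.
\]
A point of $\cE(\eta)$ arising from this arc and this cube has $y=y(\tau)+O(\eta)$, for some $\tau$ with $F''(y(\tau),\tau)\ll\eta$. The last condition is semialgebraic of bounded complexity in the point of $\ell_\mu$, so it defines $O(1)$ intervals of $\tau$. On each of them, $y(\tau)$ varies by $O(\eta)$. This proves the claim.

Put $\cE_2=\cE(s/\rho)$. For $s\le r\le\rho$ we apply the claim with $\eta=r/\rho$. A ball of radius $\eta$ in $\tilde g$ lifts to a subset of $\cB$ covered by $\ll r^{-2}(\kappa/\rho)^2$ balls of radius $r$. This gives the covering required of a $2$-thin set. For $r\ge\rho$ the requirement holds for all of $\cB$.

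If $g\notin\cE_2$, then at each point where $|F|\le C_0\delta/\rho\le s/\rho$, we have $|F'|>s/\rho$ or $|F''|>s/\rho$. Each of these conditions defines $O(1)$ intervals. The time spent in the set is therefore $\ll\delta/s+(\delta/s)^{1/2}$, which proves \eqref{w2}.

\subsection{High order contact}

Now let $v_m$ be a coordinate of $v=v(g)$ of largest modulus, and put
\[
\hat v=v/v_m,\qquad F=\omega_g/v_m=\det(\hat v,n_g(\xi),n_g(\xi^2)).
\]
We shall show that, for $g$ outside a $0$-thin set and all $\eta>0$,
\begin{equation}\label{tenth}
\operatorname{length}\{x\in\ell_\mu:|F(x)|\le\eta\}\ll(\eta/s^2)^{1/10}.
\end{equation}
Taking $\eta=C_0\delta\kappa\rho/|v_m|$ gives \eqref{w0}.

The curve $\ell_\mu$ lies on the complex curve $\mathcal C\subset\C^3$ defined by
\[
x_1^2+x_2^2+x_3^2=r_0^2,\qquad 2x_1x_2x_3-\sum\mu_ix_i^2=\det\lambda-\det\mu,
\]
where $2r_0^2=\|\lambda\|^2-\|\mu\|^2$. This curve has degree six. It meets the plane at infinity transversally, at
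\[
p_1=(0:1:i),\qquad p_2=(i:0:1),\qquad p_3=(1:i:0)
\]
and their conjugates. In particular it is reduced.

We regard $F$ as a cubic polynomial in $x$ with parameters $(\lambda,\mu,\hat v,\cL)$. We have $\cL=O(c)$, and $F=\hat v\cdot Z$ when $\cL=0$. The set of $(\lambda,\mu,\hat v,x^0)$, with $x^0$ a real point of $\mathcal C$, is compact. It therefore suffices to prove \eqref{tenth} for $x$ near $x^0$ and parameters near a base point $(\lambda,\mu,\hat v,0)$, and then to take $c$ small.

Moreover, it suffices to show that $u(x)$ lies in $O(1)$ intervals of length $\ll(\eta/s^2)^{1/10}$, for each of three independent real linear forms $u$, which may depend on the base point. There are two cases.

\medskip\noindent\emph{Case 1: no component of $\mathcal C$ through $x^0$ lies in a plane $\hat v\cdot x=\mathrm{const}$.}
We first show that, at the base point, $F|_{\mathcal C}$ vanishes at $x^0$ with multiplicity at most $10$. The computation is an instance of the L\^e--Greuel formula. By Lemma \ref{speed}, there are three possibilities.
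\begin{enumerate}
\item[(i)] $Z(x^0)\ne0$, and $\mathcal C$ has one smooth branch at $x^0$.
\item[(ii)] After a permutation, $x^0=(x_1,0,0)$ with $x_1\ne0$. On the sphere, the second equation has quadratic part
\[
2x_1x_2x_3+(\mu_1-\mu_2)x_2^2+(\mu_1-\mu_3)x_3^2.
\]
This is nondegenerate, because $\mu_1$ is not an eigenvalue of the lower $2\times2$ block of $\xi$. So $\mathcal C$ has a node, and $Z$ vanishes to order one on each of its two branches.
\item[(iii)] $x^0=0$. Then $\mu$ is regular, and the cones $\sum x_i^2=0$ and $\sum\mu_ix_i^2=0$ meet transversally in four lines. So $\mathcal C$ has four smooth branches, and $Z$ vanishes to order two on each.
\end{enumerate}
Let the plane $\hat v\cdot(x-x^0)=0$ meet the branches with multiplicities $k_i$. B\'ezout's theorem gives $\sum k_i\le6$. As $Z$ is tangent to $\mathcal C$, the order of $\hat v\cdot Z$ on the $i$th branch is $k_i-1+\operatorname{ord}Z$. The total is at most $5$, $6$ or $10$ in the three cases.

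Choose $u$ generic. For parameters near the base point and $\zeta$ near $u(x^0)$, let $N(\zeta)$ be the product of the values of $F$ at the points of $\mathcal C\cap\{u=\zeta\}$ near $x^0$, with multiplicity. It is holomorphic in $\zeta$ and continuous in the parameters. At the base point it vanishes at $u(x^0)$ to some order $k\le10$. By Rouch\'e's theorem, there are $\zeta_1,\dots,\zeta_k$ such that
\[
|F(x)|\gg|N(u(x))|\gg\prod_{i=1}^k|u(x)-\zeta_i|
\]
for $x\in\mathcal C$ near $x^0$. This proves \eqref{tenth}, with no exceptional set.

\medskip\noindent\emph{Case 2: some component through $x^0$ lies in such a plane.}
The component passes through one of the $p_i$ or its conjugate, and $\hat v$ is real. After a permutation we may therefore assume that $\hat v=(1,0,0)$, and that $x_1$ is a real constant on the component. The leading term of the second equation at infinity gives $\pm2ix_1=\mu_2-\mu_3$. So $x_1=0$ and $\mu_2=\mu_3$. Then $r_0\ne0$, since $\mu$ is not regular, and so this case only arises when $\kappa\gg1$.

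At the base point, $\mathcal C$ is the union of the conic $x_1=0$ and the quartic $2x_2x_3=(\mu_1-\mu_2)x_1$, both on the sphere. Also $F=x_1(x_2^2-x_3^2)$. By B\'ezout's theorem, $x_2^2-x_3^2$ has eight zeros on the quartic, counted with multiplicity. None is at infinity, and none has $x_1=0$. These are isolated zeros of $F$ on $\mathcal C$, so they persist when the parameters are perturbed.

Choose $u$ to be nonzero at the six points at infinity, and to separate $x^0$ from these eight zeros. Let $N(\zeta)$ now be the product of $F$ over all six points of $\mathcal C\cap\{u=\zeta\}$. This is a polynomial of degree at most $18$. If it is nonzero, eight of its roots are bounded away from $u(x^0)$. There are thus $k\le10$ roots $\zeta_i$ in a small fixed disc about $u(x^0)$, and for $x\in\mathcal C$ near $x^0$ we have
\begin{equation}\label{global}
|F(x)|\gg|N(u(x))|\gg\|N\|\prod_{i=1}^k|u(x)-\zeta_i|.
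\end{equation}
Here $\|N\|$ is any fixed norm on polynomials of degree at most $18$.

Fix a large $\zeta_0$. For $\zeta\in[\zeta_0,2\zeta_0]$, the six points are $\beta_1(\zeta),\beta_2(\zeta),\beta_3(\zeta)$ and their conjugates, where $\beta_i$ is the branch through $p_i$. These depend analytically on $(\zeta,\lambda,\mu)$. As $x_1(x_2^2-x_3^2)$ does not vanish at $p_2$ or $p_3$, we have $|F(\beta_2)|,|F(\beta_3)|\gg1$. Hence
\[
\|N\|\gg e(g)^2,\qquad e(g):=\sup_{\zeta\in[\zeta_0,2\zeta_0]}|F(\beta_1(\zeta))|.
\]
So \eqref{global} gives \eqref{tenth} unless $e(g)\le s$. It remains to show that this condition defines a $0$-thin set.

We regard $F\circ\beta_1$ as a smooth function of $(v_1,g_{23})$ and $y=(\hat v_2,\hat v_3,g_{12},g_{13})$, and compute its derivative in $y$ at the base point. There $\beta_1$ parametrises an arc of the conic, and $v=0$. In the determinant defining $F$, we may replace $\xi^2$ by $Q=\xi^2+\mu_2\xi$. On the conic, using $\mu_1=-2\mu_2$, we find
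\[
Q^o=(x_2x_3,0,0),\qquad Q_{22}-Q_{11}=-x_2^2,\qquad Q_{33}-Q_{11}=-x_3^2.
\]
By \eqref{linear}, $n_g(Q)=(x_2x_3,\,g_{13}x_3^2,\,g_{12}x_2^2)$ to first order. Also $n_g(\xi)=(0,x_2,x_3)+O(\|y\|)$, and so
\[
F=\hat v_2\,x_2x_3^2-\hat v_3\,x_2^2x_3+g_{12}\,x_2^3-g_{13}\,x_3^3+O(\|y\|^2).
\]
The four monomials are linearly independent on any arc of the conic. The derivative in $y$ is therefore injective, and remains so near the base point.

It follows that if $e(g)\le r$ and $(v_1,g_{23})$ lies in a ball of radius $r$, then $y$ lies in a ball of radius $O(r)$. So the set where $e(g)\le s$ is covered by $O(r^{-4})$ balls of radius $r$ in $G$, for every $r\in[s,1]$. As $\kappa\gg1$, it is $0$-thin. Taking $\cE_0$ to be the union of these sets over the finitely many base points completes the proof of Proposition \ref{level}.\qed

\end{document}
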